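\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem*{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title{On the detection of KAM curves by Mather's $\beta$-function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider Mather's $\beta$-function for an arbitrary smooth area-preserving twist map. We prove that if $\beta$ has a Taylor expansion of sufficiently high order at one irrational number, with positive second derivative, then the map has a $C^\infty$ invariant curve with that rotation number. For Diophantine numbers the condition is also necessary, so $\beta$ determines the set of frequencies of KAM curves. We also prove that, if the jumps of $\beta'$ decay fast enough, almost every cohomology class is either resonant or carried by a KAM curve.
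\end{abstract}

\maketitle

\section{Introduction}

This paper is about the information contained in the regularity of \emph{Mather's $\beta$-function}, which assigns to each rotation number the least average action of the orbits of a twist map with that rotation number. For a convex billiard it is equivalent to the maximal marked length spectrum. Carminati, Marmi, Sauzin and Sorrentino \cite{CMSS} single out two problems:

\smallskip
\noindent a) \emph{What does the smoothness of $\beta$ imply about the dynamics?}

\noindent b) \emph{Which features of the map can be recovered from $\beta$?}
\smallskip

At rational numbers Mather \cite{Ma} gave a complete answer to the first: $\beta$ is differentiable at $p/q$ exactly when there is an invariant curve of periodic points with rotation number $p/q$. See \cite{MS} for surfaces. At irrational numbers $\beta$ is always differentiable, so a criterion has to involve higher derivatives.

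The known results at irrational numbers go from the dynamics to $\beta$. A KAM curve makes $\beta$ smooth and strongly convex at its frequency (see \cite{Si,KS}). For small analytic standard-like maps, the restriction of $\beta$ to a Diophantine set even has a $C^1$-holomorphic extension \cite{CMSS}, a result developed further in \cite{FKT,He}. At the other extreme, uniform hyperbolicity makes $\beta$ flat \cite{KS}. It also makes $\beta'$ a pure jump function, as conjectured by Aubry \cite{Au} and proved by Shi and Xue \cite{SX}.

Our goal is to go in the opposite direction. We show that the behaviour of $\beta$ at a \emph{single} irrational point can force the Aubry--Mather set to be a $C^\infty$ curve (Theorem~\ref{th:main}). The map need not be close to integrable, and no invariant curve or arithmetic condition is assumed. For Diophantine frequencies this gives an exact counterpart of Mather's criterion, and shows that the set of KAM frequencies is an invariant of $\beta$ (Corollary~\ref{cor:kam}). The same method shows that the continuous part of $\beta'$ comes entirely from KAM curves as soon as the jumps of $\beta'$ are small (Theorem~\ref{th:ae} and Corollary~\ref{cor:aubry}).

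The main new tool is an inequality for the convex conjugate $\alpha$ of $\beta$ (Proposition~\ref{pr:simpson}). Up to explicit errors, \emph{Simpson's rule overestimates $\int\alpha$}, and the excess measures how unevenly the weak KAM solutions are spaced. It is proved by counting crossings between orbit segments in two ways. Such counts are classical in integral geometry, and related volume arguments underlie the work of Burago and Ivanov \cite{BI}. We use Moser's interpolation of a twist map by straight segments \cite{Mo}, and the ordering of weak KAM solutions proved by Arnaud and Zavidovique \cite{AZ}. The latter also showed, for $C^0$-integrable maps, that the derivative of these solutions in the cohomology class is a semi-conjugacy.

Section~\ref{sec:syn} recalls the background. The results are stated in Section~\ref{sec:main} and proved in Section~\ref{sec:proof}, after the intermediate results of Section~\ref{sec:int}. One regularity statement is proved in Appendix~\ref{app}.

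\section{A synopsis of Aubry--Mather and weak KAM theory}\label{sec:syn}

References for this section are \cite{MF,Si,AZ}. Let $\T=\R/\Z$. Let $h\in C^\infty(\R^2)$ satisfy $h(x+1,x'+1)=h(x,x')$, and assume that
\[
b:=-\partial_1\partial_2h
\]
is bounded below by a positive constant. The associated \emph{twist map} $F(x,y)=(x',y')$ of $\T\times\R$ is defined by $y=-\partial_1h(x,x')$ and $y'=\partial_2h(x,x')$. Standard-like maps correspond to $h=\frac12(x'-x)^2+G(x)$. Twist maps of a bounded annulus, such as billiards in smooth domains with positively curved boundary, reduce to this setting by modifying $h$ away from the minimizers under consideration \cite{MF}.

\begin{definition}
The number $\beta(\om)$ is the average action $\lim\frac1{2N}\sum_{|j|<N}h(x_j,x_{j+1})$ of a minimal configuration with rotation number $\om$. We set $\alpha(c)=\sup_\om\,(c\om-\beta(\om))$.
\end{definition}

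The function $\beta$ is strictly convex and differentiable at irrationals. Hence $\om(c):=\alpha'(c)$ is continuous and non-decreasing, and takes each irrational value once. Fractions are always in lowest terms. The \emph{plateau} of $p/q$ is the interval $\{c:\om(c)=p/q\}$. Its length is the jump
\[
J(p/q)=\beta'(p/q+0)-\beta'(p/q-0).
\]
We write $\cP$ for the union of the plateaus, and $|\cdot|$ for Lebesgue measure.

An \emph{invariant curve} is an invariant graph over $\T$. It is Lipschitz and its orbits are minimizing. It need not be differentiable, even for smooth maps and irrational rotation numbers \cite{Wa}.

\begin{definition}
A \emph{KAM curve} is a $C^\infty$ invariant curve with Diophantine rotation number.
\end{definition}

By the Herman--Yoccoz theorem \cite{Yo}, the dynamics on a KAM curve is $C^\infty$ conjugate to a rotation.

\begin{definition}
A (weak KAM) \emph{solution of class $c$} is a continuous $u\colon\R\to\R$ such that $u(x+1)=u(x)+c$ and
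\[
u(x')=\min_x\,[u(x)+h(x,x')]+\alpha(c).
\]
We associate with it the functions
\[
\tilde u(x)=\max_{x'}\,[u(x')-h(x,x')]-\alpha(c),\qquad
L(x,x')=\tilde u(x)+h(x,x')+\alpha(c)-u(x').
\]
\end{definition}

Thus $\tilde u\le u$ and $L\geq0$. Solutions exist for every $c$. We use the following facts, in which all bounds are uniform for $c$ in a compact interval.

\begin{itemize}
\item[(W1)] The set $\{L=0\}$ is the graph of a non-decreasing Lipschitz map $f$, with $f(x+1)=f(x)+1$ and $f-\id$ bounded. One has $\tilde u'(x)=-\partial_1h(x,f(x))$. Also $u'(f(x))=\partial_2h(x,f(x))$ whenever $u$ is differentiable at $f(x)$.
\item[(W2)] There is a minimal Aubry--Mather set with rotation number $\om(c)$ on whose projection $\cA$ one has $u=\tilde u$, and on which $f$ is the projected dynamics. If $\om(c)$ is irrational, then $\cA$ is either the whole circle or a Cantor set.
\item[(W3)] If $u_1,u_2$ are solutions of classes $c_1,c_2$ with $\om(c_1)<\om(c_2)$, then $u_1'<u_2'$ almost everywhere \cite{AZ}. Hence $f_1\le f_2$.
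\end{itemize}

Let us recall why (W1) holds. The set $\{L=0\}$ projects onto both axes, and it is monotone because $b>0$. Every $x'$ is the second coordinate of a zero of $L$ whose first coordinate lies in $\{u=\tilde u\}$. By monotonicity, $\{L=0\}$ is therefore horizontal over each component of $\{u>\tilde u\}$. On $\{u=\tilde u\}$ the semiconcave function $u$ touches the semiconvex function $\tilde u$ from above, so they have a common derivative which is Lipschitz on that set. This derivative determines $x'$ by the twist condition.

\section{Statement of the main results}\label{sec:main}

We say that $\beta$ is \emph{smooth at $\om$} if for every $N$ there is a polynomial $p_N$ with $\beta(\om+s)=p_N(s)+O(|s|^N)$. It is \emph{flat at $\om$} if all the $p_N$ can be taken affine. Our main result is:

\begin{theorem}\label{th:main}
Let $\om$ be irrational.
\begin{itemize}
\item[(i)] Suppose that there is a polynomial $p$ such that
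\begin{equation}\label{eq:hyp}
\beta(\om+s)=p(s)+O(|s|^9)\quad\text{as }s\to0,\qquad p''(0)>0 .
\end{equation}
Then $F$ has a $C^\infty$ invariant curve with rotation number $\om$, on which it is $C^1$ conjugate to a rotation.
\item[(ii)] If $\beta$ is smooth and not flat at $\om$, then \eqref{eq:hyp} holds.
\end{itemize}
\end{theorem}

In particular, in a region without invariant curves, $\beta$ is flat at every irrational point at which it is smooth. For Diophantine numbers we obtain a characterization.

\begin{corollary}\label{cor:kam}
For a Diophantine number $\om$, the following are equivalent:
\begin{itemize}
\item[(a)] $F$ has a KAM curve with rotation number $\om$;
\item[(b)] $\beta$ is smooth and not flat at $\om$;
\item[(c)] $\beta$ satisfies \eqref{eq:hyp}.
\end{itemize}
Consequently, two twist maps with the same $\beta$-function have KAM curves at exactly the same frequencies.
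\end{corollary}

\begin{proof}
Theorem~\ref{th:main} gives (b)$\Rightarrow$(c)$\Rightarrow$(a). The implication (a)$\Rightarrow$(b) is classical, and we recall the argument. For the lift $V$ of a circle diffeomorphism, put
\begin{equation}\label{eq:EL}
E_\om(V)(\theta)=\partial_2h\big(V(\theta-\om),V(\theta)\big)+\partial_1h\big(V(\theta),V(\theta+\om)\big).
\end{equation}
One always has $\int_\T E_\om(V)V'\,d\theta=0$. A KAM curve gives a smooth $U$ with $E_\om(U)=0$. Truncating the Lindstedt series gives $U_s=U\circ(\id+s\zeta_1+\dots+s^N\zeta_N)$ with $E_{\om+s}(U_s)=O(|s|^{N+1})$.

Choose a periodic $W_s=O(|s|^{N+1})$ with $W_s'\circ U_s=-E_{\om+s}(U_s)$. Then $U_s$ parametrizes an invariant curve for the generating function $h(x,x')+W_s(x)$, and its orbits are minimizing. Therefore
\[
\beta(\om+s)=\int_\T h\big(U_s(\theta),U_s(\theta+\om+s)\big)\,d\theta+O(|s|^{N+1}).
\]
The integral is a smooth function of $s$. Its second derivative at $0$ is $(\int_\T d\theta/a)^{-1}>0$, where $a(\theta)=b(U(\theta),U(\theta+\om))\,U'(\theta)U'(\theta+\om)$.
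\end{proof}

Our second result assumes no Taylor expansion. Only the size of the jumps of $\beta'$ enters.

\begin{theorem}\label{th:ae}
For almost every $c$ such that
\begin{equation}\label{eq:thin}
|\cP\cap[c-r,c+r]|=O(r^6)\quad\text{as }r\to0,
\end{equation}
one has $\om'(c)>0$, and $F$ has a KAM curve with rotation number $\om(c)$.
\end{theorem}

\begin{corollary}\label{cor:aubry}
Let $\Omega$ be an open interval with $\sum_{p/q\in\Omega}J(p/q)^{1/7}<\infty$. Then on $\Omega$ the measure $d\beta'$ is the sum of its atoms and of an absolutely continuous measure carried by the frequencies of KAM curves. If there is no KAM curve with frequency in $\Omega$, then $\beta'$ is a pure jump function on $\Omega$; that is, the devil's staircase is complete.
\end{corollary}

\begin{proof}
By the Borel--Cantelli lemma, almost every $c\notin\cP$ with $\om(c)\in\Omega$ is at distance at least $J(p/q)^{1/7}$ from the plateau of $p/q$, for all but finitely many $p/q\in\Omega$. For small $r$, the plateaus meeting $[c-r,c+r]$ then have $J\le r^7$. Their total length is at most $r^6\sum J^{1/7}$, so Theorem~\ref{th:ae} applies.

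Now $d\beta'$ is the image of Lebesgue measure under $c\mapsto\om(c)$. The part coming from $\{\om'>0\}$ is absolutely continuous, because $\om'$ vanishes almost everywhere on the preimage of a null set.
\end{proof}

\begin{remark}
When $h$ is analytic, KAM curves are analytic by the regularity theorem of \cite{GL}. For analytic standard-like maps, Corollary~\ref{cor:kam} is thus a non-perturbative converse to the fact that analytic KAM curves make $\beta$ regular.

We do not claim that the exponents $9$, $6$ and $1/7$ are optimal. Corollary~\ref{cor:aubry} requires no hyperbolicity, and it applies for instance when $\Omega$ is bounded and $J(p/q)=O(q^{-15})$. We do not know how to remove its summability assumption.
\end{remark}

\section{Intermediate results}\label{sec:int}

All classes belong to a fixed compact interval. In the first two subsections, constants implied by $\lesssim$, $\asymp$ and $O(\cdot)$ depend only on $h$ and this interval. We write $\|\cdot\|$ for the supremum norm, and $m$ for the measure $b\,dx\,dx'$ on $\R^2$. The group $\Z$ acts diagonally on $\R^2$.

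\subsection*{Counting crossings}

A \emph{band} $A$ over $I_A=[c_1,c_2]$ is given by solutions $u_1,u_2$ of classes $c_1,c_2$ with $\om(c_1)<\om(c_2)$. We identify it with the region $\{f_1(x)<x'\le f_2(x)\}$, and set
\begin{gather*}
|A|=c_2-c_1,\qquad \alpha_A=\alpha(c_2)-\alpha(c_1),\\
g_A=u_2-u_1,\qquad \tilde g_A=\tilde u_2-\tilde u_1,\qquad \pi_A=g_A-\tilde g_A .
\end{gather*}
By (W1), the $x$-marginal of $m|_A$ is $d\tilde g_A$, and its $x'$-marginal is $dg_A$. So $g_A$ and $\tilde g_A$ are non-decreasing, $m(A/\Z)=|A|$, and $\pi_A$ is periodic.

We think of $(x,x')$ as the segment $t\mapsto(1-t)x+tx'$, $0\le t\le1$. Two segments $(x,x')$ and $(y,y')$ \emph{cross} if $(x-y)(x'-y')<0$. Let $\cX(A,B)$ be the $m\otimes m$ measure of the crossing pairs in $A\times B$, modulo simultaneous integer translations. Let $\cX(A)=\frac12\cX(A,A)$.

\begin{lemma}\label{le:cross}
If the band $A$ lies below the band $B$, then
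\[
\Big|\cX(A,B)-\int_{I_A}\!\int_{I_B}\big(\om(c')-\om(c)\big)\,dc'\,dc\Big|\le |B|\,\|\pi_A\|+|A|\,\|\pi_B\| .
\]
\end{lemma}

\begin{proof}
Consider one solution and a point $(x,x')$ above the graph of $f$. By (W1), for almost every $y'\in(f(x),x')$ we have $\partial_2L(x,y')=\int_x^{f^{-1}(y')}b(y,y')\,dy$. Hence
\[
L(x,x')=m\{(y,y'):y>x,\ f(y)<y'<x'\}.
\]
The symmetric formula holds below the graph. Subtract these formulas for the two solutions bounding $A$. For every $(x,x')$ this gives
\begin{equation}\label{eq:crofton}
m\big(A\cap\{y>x,\,y'<x'\}\big)-m\big(A\cap\{y<x,\,y'>x'\}\big)=g_A(x')-\tilde g_A(x)-\alpha_A .
\end{equation}
For $(x,x')\in B$ the second term on the left vanishes. Integrating over $B/\Z$ yields
\[
\cX(A,B)=\int_{B/\Z}\big(g_A(x')-g_A(x)\big)\,dm+\int_\T\pi_A\,d\tilde g_B-\alpha_A|B| .
\]
By Fubini's theorem, and by \eqref{eq:crofton} applied to $B$ at the point $(s,s)$, the first integral equals
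\[
\int_\T\Big(m\big(B\cap\{y<s<y'\}\big)-m\big(B\cap\{y'<s<y\}\big)\Big)\,dg_A(s)=\int_\T(\alpha_B-\pi_B)\,dg_A .
\]
Finally, $\alpha_B|A|-\alpha_A|B|$ is the double integral in the statement.
\end{proof}

The errors in Lemma~\ref{le:cross} come only from resonances. For an interval $I$ of classes, let $\ell_{p/q}$ be the length of its intersection with the plateau of $p/q$, and define
\begin{equation}\label{eq:w}
w(I)=\sum_{p/q}\ell_{p/q}\Big(\frac1q+\frac{\ell_{p/q}}{|I|}\Big)\ \le\ 2\,|I\cap\cP| .
\end{equation}

\begin{lemma}\label{le:self}
For every band $A$ one has $\|\pi_A\|\le w(I_A)$ and
\[
\cX(A)=\iint_{\{c<c'\}\subset I_A^2}\big(\om(c')-\om(c)\big)\,dc\,dc'+O\big(|A|\,w(I_A)\big).
\]
\end{lemma}

\begin{proof}
Let $\om_i=\om(c_i)$. We first show that, if $[\om_1,\om_2]\subset[p/q-\zeta,\,p/q+\zeta]$, then
\begin{equation}\label{eq:phase}
\|\pi_A\|\le\varrho\,|A|,\qquad \varrho:=1/q+6q\zeta .
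\end{equation}
Put $\Theta=g_A/|A|$ and $\bar\om=\alpha_A/|A|\in[\om_1,\om_2]$. Let $\cA_1,\cA_2\subset\R$ be the lifts of the sets in (W2).

For $x\in\cA_1$ and $x'=f_1(x)$, we have $u_1(x')=u_1(x)+h(x,x')+\alpha(c_1)$ and $u_2(x')\le u_2(x)+h(x,x')+\alpha(c_2)$. Hence
\[
d(x):=\bar\om-\Theta(f_1(x))+\Theta(x)\ge0 .
\]
Since $\Theta-\id$ is periodic, the mean of $d$ for an invariant measure on $\cA_1/\Z$ is $\bar\om-\om_1\le2\zeta$. So some orbit $(x_j)$ in $\cA_1$ has $\sum_{0\le j<q}d(x_j)\le2q\zeta$. Then $\Theta(x_j)-\Theta(x_0)$ is within $3q\zeta$ of $jp/q$ for $0\le j<q$. It follows that $\Theta(\cA_1)$ meets every half-open interval of length $\varrho$. The same argument, with $d\le0$, applies to $\cA_2$.

Given $x$, choose $a\in\cA_1$ with $\Theta(x)<\Theta(a)\le\Theta(x)+\varrho$. Then $a>x$. Also $\pi_A(a)=u_2(a)-\tilde u_2(a)\ge0$. Thus
\[
\tilde g_A(x)\le\tilde g_A(a)\le g_A(a)\le g_A(x)+\varrho|A| .
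\]
Using a point of $\cA_2$ to the left of $x$, where $\pi_A\le0$, gives $\tilde g_A(x)\ge g_A(x)-\varrho|A|$. This proves \eqref{eq:phase}.

Now cut $[\om_1,\om_2]$ at finitely many irrational numbers, and choose a solution for each of them. By (W3) this cuts $A$ into bands $A_i$, with $\pi_A=\sum\pi_{A_i}$. Let the mesh tend to zero, and let $A_{i(c)}$ be the band over $c$.

By \eqref{eq:phase} with $q=1$, the ratios $\|\pi_{A_{i(c)}}\|/|A_{i(c)}|$ are bounded. Their upper limit is at most $1/q$ if $\om(c)=p/q$. It is $0$ if $\om(c)$ is irrational, as one sees by using the convergents of $\om(c)$. Similarly, $|A_{i(c)}|$ tends to $\ell_{p/q}$ in the first case and to $0$ in the second. Integrating in $c$ gives
\[
\limsup\sum_i\|\pi_{A_i}\|\le\sum_{p/q}\frac{\ell_{p/q}}q,\qquad
\limsup\sum_i|A_i|^2\le\sum_{p/q}\ell_{p/q}^2 .
\]
This proves the first assertion.

For the second, write $\cX(A)=\sum_{i<j}\cX(A_i,A_j)+\sum_i\cX(A_i)$, and apply Lemma~\ref{le:cross} to the first sum. A segment crosses boundedly many translates of another, so $\cX(A_i)\lesssim|A_i|^2$. The diagonal blocks of the double integral tend to zero with the mesh.
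\end{proof}

\subsection*{An inequality for Simpson's rule}

We now count crossings according to where they occur. For $X\in\T$ and $0\le t<1$, the segments passing through $X$ at time $t$ are $(X-tv,\,X+(1-t)v)$, with $v\in\R$. Those in a band $A$ have slopes $v$ in an interval $(v_1,v_2]$. Put
\[
b_{X,t}(v)=b\big(X-tv,X+(1-t)v\big),\qquad P_A(X,t)=\int_{v_1}^{v_2}b_{X,t}(v)\,dv .
\]
Then $P_A(\cdot,t)$ is the density of the image of $m|_A$ under evaluation at time $t$. In particular $\int_\T P_A\,dX=|A|$. The maps $(1-t)\id+tf_i$ have slopes at least $1-t$, so
\begin{equation}\label{eq:lip}
\operatorname{Lip}P_A(\cdot,t)\lesssim(1-t)^{-1}.
\end{equation}
A crossing pair is determined by the crossing point $(X,t)$ and the two slopes $v<v'$. In these coordinates a direct computation of the Jacobian gives
\begin{equation}\label{eq:BP}
m\otimes m=(v'-v)\,b_{X,t}(v)\,b_{X,t}(v')\,dv\,dv'\,dX\,dt .
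\end{equation}
Below, $\iint$ without a domain means $\int_0^1\!\int_\T\cdot\;dX\,dt$. By \eqref{eq:BP},
\begin{equation}\label{eq:cube}
\cX(A)\asymp\iint P_A^3 .
\end{equation}
Define the error in Simpson's rule for $\alpha$:
\[
\cS(c,\eps)=\frac\eps3\big(\alpha(c-\eps)+4\alpha(c)+\alpha(c+\eps)\big)-\int_{c-\eps}^{c+\eps}\alpha .
\]

\begin{proposition}\label{pr:simpson}
Let $A$ and $B$ be bands over $[c-\eps,c]$ and $[c,c+\eps]$, with the same solution of class $c$. Put $\Delta=\om(c+\eps)-\om(c-\eps)$ and $w=w([c-\eps,c+\eps])$. There are positive constants $\kappa$ and $C$, depending only on $h$ and the fixed interval of classes, such that
\[
\kappa\iint|P_A-P_B|^3\ \le\ \cS(c,\eps)+C\big((\eps^2\Delta)^{3/2}+\eps w\big).
\]
Moreover, the maximal vertical width $M$ of $A\cup B$ satisfies $M^4\lesssim\eps^2\Delta+\eps w$.
\end{proposition}

\begin{proof}
We compute $\cX^*:=6\cX(A)+6\cX(B)-2\cX(A,B)$ in two ways.

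\emph{Step 1.} The double integral in Lemma~\ref{le:self} equals $\eps(\alpha(c-\eps)+\alpha(c))-2\int_{c-\eps}^c\alpha$ for $A$, and similarly for $B$. The one in Lemma~\ref{le:cross} equals $\eps(\alpha(c+\eps)-2\alpha(c)+\alpha(c-\eps))$. Therefore
\begin{equation}\label{eq:global}
\cX^*=12\,\cS(c,\eps)+O(\eps w).
\end{equation}

\emph{Step 2.} Fix $(X,t)$ and write $P=P_A(X,t)$, $Q=P_B(X,t)$. Use the coordinate $\eta$ with $d\eta=b_{X,t}(v)\,dv$, chosen so that $A$ corresponds to $(-P,0]$ and $B$ to $(0,Q]$. Then
\[
v=v_0+k_0\eta+\tfrac12k_1\eta^2+O(|\eta|^3),\qquad k_0\asymp1,\quad k_1=O(1).
\]
By \eqref{eq:BP}, the densities at $(X,t)$ of $\cX(A)$, $\cX(B)$ and $\cX(A,B)$ are, up to $O((P+Q)^5)$,
\[
\frac{k_0P^3}6-\frac{k_1P^4}{12},\qquad
\frac{k_0Q^3}6+\frac{k_1Q^4}{12},\qquad
\frac{k_0PQ(P+Q)}2+\frac{k_1PQ(Q^2-P^2)}6 .
\]
So the density of $\cX^*$ is
\[
k_0(P+Q)(P-Q)^2+O\big(|P-Q|(P+Q)^3\big)+O\big((P+Q)^5\big).
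\]
By Young's inequality this is at least $\frac{k_0}2(P+Q)(P-Q)^2-C(P+Q)^5$. Since $P+Q\ge|P-Q|$, it remains to prove
\begin{equation}\label{eq:fifth}
\iint(P+Q)^5\lesssim(\eps^2\Delta)^{3/2}+\eps w .
\end{equation}

\emph{Step 3.} Let $D=A\cup B$, bounded by the maps $f_-\le f_+$. Let $Y(X,t)\asymp P+Q$ be the length of its interval of slopes. By Lemma~\ref{le:self} and \eqref{eq:cube},
\[
\iint Y^3\asymp\cX(D)\lesssim\eps^2\Delta+\eps w .
\]
The maps $f_\pm$ are monotone and Lipschitz, so $D$ contains a square of side $\gtrsim M$. Half of the pairs of points of a square cross. Hence $M^4\lesssim\cX(D)$, which is the last assertion of the proposition.

By monotonicity, the closure of $D$ also contains the rectangle whose opposite corners are the two extreme segments through $(X,t)$. This rectangle has horizontal side $tY$ and vertical side $(1-t)Y\le M$. Thus $Y\le2M$ when $t\le\frac12$.

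Let $t\ge\frac12$. The measure of the rectangle is $\gtrsim(1-t)Y^2$. It is also at most the increment of $g_D$ on an interval of length $(1-t)Y$. Since $\tilde g_D'\lesssim M$ and $\|g_D-\tilde g_D\|\le w$, that increment is $\lesssim M(1-t)Y+w$.

In both cases $Y^2\lesssim M^2+w/(1-t)$. As $Y$ is bounded, it follows that
\[
Y^5\lesssim M^2Y^3+\min\Big(1,\frac w{1-t}\Big)^2\,Y .
\]
Since $\int_\T Y\,dX\lesssim\eps$, integration gives $\iint Y^5\lesssim\cX(D)^{3/2}+\eps w$. This proves \eqref{eq:fifth}.
\end{proof}

\subsection*{A criterion for smooth invariant curves}

We need the following statement, whose proof is deferred to the appendix.

\begin{proposition}\label{pr:boot}
Suppose that the dynamics on an invariant curve is conjugate to a rotation by a diffeomorphism of class $C^{1+\sigma}$, with $0<\sigma<1$. Then the curve is $C^\infty$.
\end{proposition}

\begin{proposition}\label{pr:crit}
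Let $\om(c)$ be irrational and let $0<\sigma\le\frac12$. Suppose that, for $\eps=2^{-n}$ and $n\to\infty$,
\begin{equation}\label{eq:crit}
\om(c+2\eps)-\om(c)=O(\eps),\quad w([c,c+2\eps])=O(\eps^{3+\sigma}),\quad \cS(c+\eps,\eps)=O(\eps^{4+\sigma}).
\end{equation}
Then $F$ has a $C^\infty$ invariant curve with rotation number $\om(c)$, on which it is $C^1$ conjugate to a rotation.
\end{proposition}

\begin{proof}
Let $\eps_n=2^{-n}$. Fix solutions of classes $c$ and $c+\eps_n$, and let $f$ and $\cA$ be associated with the first. For large $n$, the bound on $w$ shows that $[c+\eps_n,c+2\eps_n]$ is not contained in a plateau. So the rotation numbers $\om(c+\eps_n)$ are distinct. Let $A_n$ be the band over $[c,c+\eps_n]$, and put $Z_n=P_{A_n}/\eps_n$.

\emph{Step 1: uniform convergence.} Apply Proposition~\ref{pr:simpson} to $A=A_n$ and $B=A_{n-1}\setminus A_n$. Here $P_A-P_B=2\eps_n(Z_n-Z_{n-1})$, so
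\[
\iint|Z_n-Z_{n-1}|^3\lesssim\eps_n^{1+\sigma}.
\]
Multiply by $\eps_n^{-1-\sigma/2}$ and sum over $n$. For almost every $t\in(0,1)$ we get
\[
\int_\T|Z_n-Z_{n-1}|^3\,dX\le C_t\,\eps_n^{1+\sigma/2}.
\]
Fix such a $t$. By \eqref{eq:lip}, $Z_n-Z_{n-1}$ has mean zero and Lipschitz constant $O(\eps_n^{-1})$. If its supremum norm is $\delta_n$, the last integral is therefore $\gtrsim\delta_n^4\eps_n$. Hence $\delta_n\lesssim\eps_n^{\sigma/8}$, and $Z_n(\cdot,t)$ converges uniformly to a function $\rho_t$. We have
\[
|\rho_t(X)-\rho_t(X')|\lesssim\eps_n^{\sigma/8}+|X-X'|/\eps_n
\]
for all large $n$, so $\rho_t$ is H\"older continuous.

\emph{Step 2: there are no gaps.} Consider a weak limit of the probability measures $\eps_n^{-1}m|_{A_n}$ on $\R^2/\Z$. The vertical width of $A_n$ tends to zero, so this limit is carried by the graph of $f$. Its marginals on $\T$ are thus a measure $\mu$ and its image $f_*\mu$. They coincide, because $\|\pi_{A_n}\|/\eps_n\to0$ by Lemma~\ref{le:self} and \eqref{eq:crit}. By Step 1, the image of $\mu$ under the bi-Lipschitz map $X_t=(1-t)\id+tf$ is $\rho_t\,dX$.

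Suppose that $\cA$ is a Cantor set. The images of a closed gap under the iterates of $f$ are pairwise disjoint, and each has at least the $\mu$-measure of that gap. So all gaps are $\mu$-null. The continuous function $\rho_t$ then vanishes on a dense open set, hence everywhere. This is absurd, since its integral is $1$. Therefore $\cA=\T$. The Aubry--Mather set is an invariant curve, and $f$ is a minimal bi-Lipschitz homeomorphism.

\emph{Step 3: regularity.} The bi-Lipschitz map $X_t\circ f\circ X_t^{-1}$ preserves $\rho_t\,dX$. So the zero set of $\rho_t$ is closed and invariant, and by minimality it is empty. Consequently $\mu$ has a density $\rho$ bounded above and below, and
\[
\frac1{\rho_t(X_t(x))}=\frac{1-t+tf'(x)}{\rho(x)}\qquad\text{for almost every }x .
\]
The right side is affine in $t$. Using two admissible values of $t$, we express $1/\rho$ as a linear combination of two H\"older functions. Hence $x\mapsto\int_0^x\rho$ is a diffeomorphism with H\"older derivative. It conjugates $f$ to the rotation, and Proposition~\ref{pr:boot} applies.
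\end{proof}

\section{Proof of Theorems \ref{th:main} and \ref{th:ae}}\label{sec:proof}

We start with an estimate for $w$. Suppose that $\om(I)$ has length at most $\Delta$, and that all the lengths $\ell_{p/q}$ in \eqref{eq:w} are at most $\ell$. Fractions with denominator at most $Q$ are $Q^{-2}$-separated, so $\om(I)$ contains at most $1+\Delta Q^2$ of them. Summing over dyadic ranges of denominators gives
\begin{equation}\label{eq:count}
w(I)\lesssim\ell\,(1+\Delta Q)+|I|/Q\qquad\text{for every }Q\ge1 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{th:main}]
Let $c=\beta'(\om)$.

(i) For small $s$, the supremum defining $\alpha(c+s)$ is attained within $O(|s|)$ of $\om$. Hence
\[
\alpha(c+s)=\alpha_0(s)+O(|s|^9).
\]
Here $\alpha_0$, the local Legendre transform of the polynomial, is analytic and satisfies $\alpha_0''(0)>0$. Simpson's rule is exact on cubics, so $\cS(c+\eps,\eps)=O(\eps^5)$. By convexity, $\om(c+2\eps)-\om(c)=O(\eps)$.

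If $\alpha$ is affine on a subinterval of $[c,c+2\eps]$ of length $\ell$, comparing second differences of $\alpha$ and $\alpha_0$ gives $\ell^2\lesssim\eps^9$. Then \eqref{eq:count} with $Q=\eps^{-9/4}$ yields $w([c,c+2\eps])=O(\eps^{13/4})$. So \eqref{eq:crit} holds with $\sigma=\frac14$, and Proposition~\ref{pr:crit} concludes the proof.

(ii) By convexity, the first non-affine term in the expansion of $\beta$ has even degree $2k$ and positive coefficient. We must exclude $k\ge2$. In that case
\[
\alpha(c+s)=\alpha(c)+\om s+(K+o(1))\,|s|^\nu,\qquad K>0,\quad\nu=\frac{2k}{2k-1}<2 .
\]
Therefore $\Delta=\om(c+\eps)-\om(c-\eps)=O(\eps^{\nu-1})$, and
\begin{equation}\label{eq:neg}
\cS(c,\eps)=2K\Big(\frac13-\frac1{\nu+1}+o(1)\Big)\eps^{\nu+1}.
\end{equation}
The leading coefficient is negative.

Let $p/q$ be at distance $r$ from $\om$. A second difference of $\beta$ at $p/q$ with step $s\le r$ gives $J(p/q)\,s\lesssim s^2+r^N$ for every $N$. Taking $s=r^{N/2}$ gives $J(p/q)=O(r^{N/2})$. By \eqref{eq:count}, $w([c-\eps,c+\eps])$ is then smaller than every power of $\eps$. Proposition~\ref{pr:simpson} now gives $\cS(c,\eps)\ge-C\eps^{3(\nu+1)/2}$, which contradicts \eqref{eq:neg}.
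\end{proof}

\begin{proof}[Proof of Theorem \ref{th:ae}]
For an integer $K\ge1$, let $E$ be the set of $c\in[-K,K]$ with $\om(c)$ irrational such that
\[
|\cP\cap[c-r,c+r]|\le Kr^6,\qquad \om(c+r)-\om(c-r)\le Kr\qquad\text{for all }r\le1/K .
\]
Since $c\mapsto\om(c)$ is differentiable almost everywhere, these sets cover almost every $c$ satisfying \eqref{eq:thin}. We may therefore fix $K$. The first two conditions in \eqref{eq:crit} hold at every point of $E$, by \eqref{eq:w}. We prove that the third holds almost everywhere on $E$.

Let $\eps$ be small and put $r=\eps^{4/9}$. Choose a smooth $\psi\colon\R\to[0,1]$ which equals $1$ on the $r$-neighbourhood of $E$, is supported in its $2r$-neighbourhood, and satisfies $|\psi''|\lesssim r^{-2}$. By Peano's formula for Simpson's rule, $\cS(\cdot,\eps)=k_\eps*\alpha''''$ in the sense of distributions. The kernel $k_\eps$ is even, is supported in $[-\eps,\eps]$, and has $\|k_\eps\|_{L^1}=\eps^5/90$. Since $\alpha''=d\om$ is a locally finite measure,
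\begin{equation}\label{eq:mean}
\Big|\int\psi(c)\,\cS(c,\eps)\,dc\Big|=\Big|\int(k_\eps*\psi'')\,d\om\Big|\lesssim\eps^5r^{-2}=\eps^{4+1/9}.
\end{equation}

Let $c\in\operatorname{supp}\psi$. Then $|\cP\cap[c-\eps,c+\eps]|\lesssim r^6=\eps^{8/3}$, so $\om(c-\eps)<\om(c)<\om(c+\eps)$. Proposition~\ref{pr:simpson} applies and bounds the negative part of $\cS$:
\[
\cS(c,\eps)_-\lesssim\eps^3\Delta(c)^{3/2}+\eps\,|\cP\cap[c-\eps,c+\eps]|,\qquad\Delta(c)=\om(c+\eps)-\om(c-\eps).
\]
On $\operatorname{supp}\psi$ we have $\Delta\lesssim r$, and $\int\psi\Delta\,dc\lesssim\eps$. The $3r$-neighbourhood of $E$ is covered by $O(1/r)$ intervals of radius $4r$ centred in $E$. So its intersection with $\cP$ has measure $O(r^5)$. Hence
\[
\int\psi(c)\,\cS(c,\eps)_-\,dc\lesssim\eps^4r^{1/2}+\eps^2r^5\lesssim\eps^{4+2/9}.
\]
Together with \eqref{eq:mean}, this gives $\int_E|\cS(c+\eps,\eps)|\,dc\lesssim\eps^{4+1/9}$. By the Borel--Cantelli lemma, $\cS(c+\eps,\eps)=O(\eps^{4+1/10})$ along $\eps=2^{-n}$, for almost every $c\in E$. Proposition~\ref{pr:crit} then provides a $C^\infty$ invariant curve with rotation number $\om(c)$.

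It remains to check the arithmetic condition. Let $c\in E$ and let $A$ be a band over $[c,c+\eps]$. Jensen's inequality, \eqref{eq:cube} and Lemma~\ref{le:self} give
\[
\eps^3\le\iint P_A^3\lesssim\eps^2\big(\om(c+\eps)-\om(c)\big)+\eps^7 .
\]
So $\om'>0$ almost everywhere on $E$. Since Liouville numbers form a null set, $\om(c)$ is Diophantine for almost every $c\in E$.
\end{proof}

\appendix

\section{Proof of Proposition \ref{pr:boot}}\label{app}

Let $f=U\circ R_\om\circ U^{-1}$ be the circle map induced on the curve. Here $R_\om$ is the rotation and $U$ is a $C^{1+\sigma}$ diffeomorphism. Then $E(U)=0$, where $E=E_\om$ is defined in \eqref{eq:EL}. The curve is the graph of $-\partial_1h(x,f(x))$, so it suffices to prove that $f$ is $C^\infty$.

We approximate $U$ by smooth maps, using finitely many Newton steps in the Lagrangian form of Levi and Moser \cite{LM}. Smoothing arguments of this kind are classical for Diophantine $\om$ and a sufficiently regular $U$ \cite{SZ,GL}; see \cite{KO} for an approach through distortion estimates. Here we damp the linearized operator, and we use the known solution $U$ to bound the corrections. This avoids small divisors.

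\subsection*{Notation}
All functions depend on a small parameter $\delta>0$. We write $v=O_*(\delta^r)$ if $\|v\|\le C_\eta\delta^{r-\eta}$ for every $\eta>0$. We write $v\in\cT^r$ if $v$ is smooth and periodic, and $v^{(k)}=O_*(\delta^{r-k})$ for all $k\geq 0$. We call $v$ \emph{tame} if it belongs to some $\cT^r$. By the interpolation inequalities, a tame $v$ which is $O_*(\delta^r)$ belongs to $\cT^r$. Put
\[
\nabla v=v(\cdot+\om)-v,\qquad\nabla^*v=v(\cdot-\om)-v .
\]

\begin{lemma}\label{le:res}
Let $a$ be continuous and periodic, with $K^{-1}\le a\le K$. Let $\cL v=\nabla^*(a\nabla v)$ and $0<\lambda\le1$. For continuous periodic $A$ and $B$, the equation $(\cL+\lambda^2)v=\nabla^*A+B$ has a unique continuous periodic solution, and
\[
\lambda\|v\|+\|\nabla v\|\le C_K\big(\|A\|+\|B\|/\lambda\big).
\]
The solution is smooth if $a$, $A$ and $B$ are smooth.
\end{lemma}

\begin{proof}
The equation expresses $v(\theta)$ as a given function plus a combination of $v(\theta\pm\om)$. The coefficients of this combination are positive, and their sum is uniformly less than $1$. The Neumann series gives existence, uniqueness and smoothness. Put $T=\lceil1/\lambda\rceil$. By linearity we may treat $A$ and $B$ separately.

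Let $A=0$. The maximum principle gives $\|v\|\le\|B\|/\lambda^2$. So $z=a\nabla v$ satisfies $\|\nabla^*z\|\le2\|B\|$. Summing $z/a=\nabla v$ over $T$ consecutive points of an orbit gives $\|z\|\lesssim\|v\|/T+T\|B\|\lesssim\|B\|/\lambda$.

Let $B=0$, and put $z=a\nabla v-A$. Then $\nabla^*z=-\lambda^2v$, and hence $\nabla\nabla^*z=-\lambda^2(z+A)/a$. The maximum principle gives $\|z\|\le\|A\|$, so $\|\nabla v\|\lesssim\|A\|$. Summing $\lambda^2v=-\nabla^*z$ over $T$ consecutive points gives $\|v\|\lesssim\|z\|/(\lambda^2T)+T\|\nabla v\|\lesssim\|A\|/\lambda$.
\end{proof}

\subsection*{The induction}
For real $n\ge0$, let $(\mathrm H_n)$ be the following statement. There are smooth circle diffeomorphisms $V$, with $V'\in\cT^0$ bounded above and below uniformly in $\delta$, such that
\[
U=V\circ(\id+\xi),\qquad e:=V'\,E(V)=\nabla^*A+B,
\]
where
\[
\xi=O_*(\delta^{1+\sigma}),\quad\nabla\xi=O_*(\delta^{1+\sigma+n}),\quad A\in\cT^{1+\sigma+n},\quad B\in\cT^{1+\sigma+2n}.
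\]
Mollifying $U$ at scale $\delta$ gives $V-U=O(\delta^{1+\sigma})$. This proves $(\mathrm H_0)$, with $A=0$. We show that $(\mathrm H_n)$ implies $(\mathrm H_{n'})$ for $n'=n+\sigma/2$.

\emph{Step 1: expansion.} Let $\hat h(\theta,\theta')=h(V(\theta),V(\theta'))$ and $a(\theta)=-\partial_1\partial_2\hat h(\theta,\theta+\om)$. Then $a\in\cT^0$, and $a$ is uniformly bounded above and below. For a periodic $\zeta$, put $\varphi=\id+\zeta$ and
\[
\cG(\zeta)=(V'\circ\varphi)\,E(V\circ\varphi)
=\partial_2\hat h\big(\varphi(\cdot-\om),\varphi\big)+\partial_1\hat h\big(\varphi,\varphi(\cdot+\om)\big).
\]
Suppose that $\zeta=O_*(\delta^{1+\sigma})$ and $\nabla\zeta=O_*(\delta^{1+\sigma+n})$. Expand in the arguments $\varphi(\theta\pm\om)$ about $\varphi(\theta)\pm\om$. The mixed third derivatives of $\hat h$ are $O_*(\delta^{-1})$, and so is $a'$. Hence
\[
\cG(\zeta)=e\circ\varphi+\nabla^*\big((a\circ\varphi)\nabla\zeta\big)+O_*\big(\delta^{-1}\|\nabla\zeta\|^2\big).
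\]
Moreover $(\nabla^*A)\circ\varphi=\nabla^*(A\circ\varphi)+O(\|A'\|\,\|\nabla\zeta\|)$ and $B\circ\varphi=B+O(\|B'\|\,\|\zeta\|)$. Setting $A_\zeta=(a\circ\varphi-a)\nabla\zeta+A\circ\varphi-A$, we obtain
\begin{equation}\label{eq:exp}
\begin{gathered}
\cG(\zeta)=e+\cL\zeta+\nabla^*A_\zeta+B_\zeta,\\
A_\zeta=O_*(\delta^{1+2\sigma+n}),\qquad B_\zeta=O_*(\delta^{1+2\sigma+2n}).
\end{gathered}
\end{equation}
If $\zeta$ is tame, then so are $A_\zeta$ and $B_\zeta$.

\emph{Step 2: the correction.} Let $\lambda=\delta^{n'}$, and define $\zeta$ by $(\cL+\lambda^2)\zeta=-e$. Differentiating $k$ times gives
\[
(\cL+\lambda^2)\zeta^{(k)}=-e^{(k)}-\sum_{j=1}^k\binom kj\nabla^*\big(a^{(j)}\nabla\zeta^{(k-j)}\big).
\]
By Lemma~\ref{le:res} and induction on $k$, we get $\lambda\|\zeta^{(k)}\|+\|\nabla\zeta^{(k)}\|=O_*(\delta^{-k-n'})$. So $\zeta$ is tame.

To bound its size, we use $\cG(\xi)=0$. By \eqref{eq:exp} applied to $\xi$,
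\[
(\cL+\lambda^2)(\xi-\zeta)=\lambda^2\xi-\nabla^*A_\xi-B_\xi .
\]
Lemma~\ref{le:res} now gives
\begin{equation}\label{eq:gain}
\xi-\zeta=O_*(\delta^{1+\sigma}),\qquad\nabla(\xi-\zeta)=O_*(\delta^{1+\sigma+n'}).
\end{equation}
In particular $\zeta\in\cT^{1+\sigma}$ and $\nabla\zeta\in\cT^{1+\sigma+n}$. So \eqref{eq:exp} applies to $\zeta$.

\emph{Step 3: the new approximation.} Put $\tilde V=V\circ(\id+\zeta)$. Since $\zeta'\in\cT^\sigma$, the derivative $\tilde V'$ has the required properties. The new error is
\[
\tilde e=(1+\zeta')\,\cG(\zeta)=(1+\zeta')\big(\nabla^*A_\zeta+B_\zeta-\lambda^2\zeta\big)=\nabla^*\tilde A+\tilde B,
\]
where
\[
\tilde A=(1+\zeta')A_\zeta,\qquad
\tilde B=(1+\zeta')(B_\zeta-\lambda^2\zeta)-(\nabla^*\zeta')\,A_\zeta(\cdot-\om).
\]
Thus $\tilde A\in\cT^{1+\sigma+n'}$ and $\tilde B\in\cT^{1+\sigma+2n'}$.

Finally, $U=\tilde V\circ(\id+\tilde\xi)$, where $\tilde\xi+\zeta\circ(\id+\tilde\xi)=\xi$. This gives $\tilde\xi=O_*(\delta^{1+\sigma})$. Applying $\nabla$ to the same identity gives
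\[
\nabla\tilde\xi=\nabla(\xi-\zeta)+O\big(\|\nabla\zeta'\|\,\|\tilde\xi\|\big)+O\big(\|\zeta'\|\,\|\nabla\tilde\xi\|\big).
\]
The last term can be absorbed into the left side. By \eqref{eq:gain}, $\nabla\tilde\xi=O_*(\delta^{1+\sigma+n'})$. This proves $(\mathrm H_{n'})$.

\subsection*{Conclusion}
The statement $(\mathrm H_n)$ therefore holds for arbitrarily large $n$. Put $f_\delta=V\circ R_\om\circ V^{-1}$, so that $f_\delta'\in\cT^0$. Evaluating at $U(\theta)$ shows that
\[
\|f-f_\delta\|\lesssim\|\nabla\xi\|=O_*(\delta^{1+\sigma+n}).
\]
Hence $f_\delta-f_{\delta/2}$ is tame and belongs to $\cT^{1+\sigma+n}$. Summing over dyadic $\delta$ shows that $f\in C^k$ for every integer $k\le n$. \qed

\end{document}
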